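# The Lukyanov–Zamolodchikov formula for sine–Gordon in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove the formula conjectured by Lukyanov and Zamolodchikov for the expectation of the vertex field $\exp(i\alpha\phi(0))$ in the infinite volume massless sine–Gordon model, for every $\beta^2<8\pi$ and throughout the Wick regime $|\Re e(\alpha)|<4\pi/\beta$. The proof uses neither the Bethe ansatz nor form factors. We place the model on a cone and derive reflection relations from an identity between Coulomb integrals and from screening. A Carlson-type theorem in the inverse cone angle then selects their solution. The argument also gives the one-point function at the tip of a cone of any angle.

## Table of contents

1. Introduction
2. Ultraviolet stability
3. The reflection identity
4. Screening on large cylinders
5. Vertex fields on cones
6. Continuation in the cone angle

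# 1 Introduction

This paper determines the expectation values of the vertex fields of the massless sine–Gordon model in infinite volume. These numbers scale as fractional powers of the coupling constant, so no expansion around the free field can see them. Lukyanov and Zamolodchikov [17] conjectured a closed formula for them, guided by the classical limit and the free fermion point.

Let $\phi_\varepsilon$ be the regularised Gaussian free field with covariance $(-\Delta)^{-1}$ and zero boundary values in the disk $B_R$ (Section 2.1). Put ${:}e^{i\alpha\phi}{:}=(a\varepsilon)^{-\alpha^2/4\pi}e^{i\alpha\phi_\varepsilon}$, with $a$ chosen so that the limiting free two-point function is asymptotic to $|x-y|^{-\alpha^2/2\pi}$ at short distance. Denote by $\langle\cdot\rangle_{R,\varepsilon}$ the expectation for the normalised weight

$$\exp\Big(2\int_{B_R}\mu\,{:}\cos(\beta\phi(x)){:}\,\mathrm dx\Big),$$

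and set $g:=\beta^2/8\pi$, $\nu:=1-g$, $\gamma(x):=\Gamma(x)/\Gamma(1-x)$.

**Theorem 1.1.** *Let $0<\beta^2<8\pi$, $\mu>0$, and $\alpha\in\mathbb C$ with $|\Re e(\alpha)|<4\pi/\beta$. With $q:=\alpha/\beta$,*

$$\lim_{R\to\infty}\lim_{\varepsilon\to0}\langle{:}e^{i\alpha\phi(0)}{:}\rangle_{R,\varepsilon}=\Big(\frac{\pi\mu}{\gamma(g)}\Big)^{gq^2/\nu}\exp\int_0^\infty\Big[\frac{\sinh^2(2gqt)}{2\sinh(gt)\sinh(t)\cosh(\nu t)}-2gq^2e^{-2t}\Big]\frac{\mathrm dt}{t}.$$

This is the formula of [17], with its mass parameter expressed through $\mu$ as in [24]. The right-hand side has poles at $\alpha=\pm4\pi/\beta$. Thus, for the massless model, the Wick regime of [13] is optimal.

We obtain Theorem 1.1 from a one-parameter family. The coupling $|x|^{\sigma-2\nu}$ describes the model on a cone of angle $\pi\sigma/\nu$.

**Theorem 1.2.** *Let $0<\beta^2<8\pi$, $\sigma>0$, and $k\in(-\frac12,\frac12)$. Take $\mu(x)=|x|^{\sigma-2\nu}\mathbb 1_{|x|>\rho}$. As $\varepsilon\to0$, then $\rho\to0$, then $R\to\infty$, the expectation of ${:}e^{ik\beta\phi(0)}{:}$ converges to*

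$$\Phi_\sigma(k):=\Big(\frac{\pi}{\gamma(g)}\Big)^{2gk^2/\sigma}\exp\int_0^\infty\Big[\frac{\sinh^2(2gkt)\sinh(\nu t)}{\sinh(\sigma t)\sinh(gt)\sinh(t)}-\frac{4g\nu k^2}{\sigma}e^{-2t}\Big]\frac{\mathrm dt}{t}.\tag{1.1}$$

The proof runs as follows. Section 2 removes the ultraviolet cutoff, and shows that an identity valid order by order for small $\beta$ holds nonperturbatively for all $\beta^2<8\pi$. Section 3 proves two such identities on a sphere with two conical points. Sections 4 and 5 show that the two points decouple in the infinite volume limit. This leaves a difference equation in $k$ with step $\sigma/2g$.

Such an equation determines its solution only up to a periodic factor. For fixed $k$, however, that factor equals one along an arithmetic progression of values of $1/\sigma$. Radial quantisation provides bounded holomorphic approximants in $1/\sigma$, and Section 6 deduces that the factor is trivial.

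## 1.1 Related literature

At $\beta^2=4\pi$ the formula was proved for $|\alpha|<\beta/2$ by Bauerschmidt–Mason–Webb [5], through bosonisation. Gubinelli–Paulovics [13] constructed the vertex fields of the massive model for $\beta^2<6\pi$ in the Wick regime, and their work is our starting point. Reflection relations were proposed by Fateev–Lukyanov–Zamolodchikov–Zamolodchikov [9], where the selection of a minimal solution is an assumption.

Finite volume measures for all $\beta^2<8\pi$ are constructed by Pelaič [21] and Bonnefont–Rajamäki–Vargas [7]; see also [19]. Section 2 follows the idea, used in [7], [12], [13], [14], of solving the flow equation to finite order and correcting probabilistically. We give a separate proof because we need complex couplings, lattices and insertions.

The duality of Lemma 3.1 is due to Baseilhac–Fateev [3], and Fateev–Litvinov [8] used it recursively for degenerate fields. Real analogues of Lemma 3.2 express the commutativity of Baxter operators [6].

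Debye screening was proved for small $\beta$ by Yang [23]. Section 4 draws on the inequalities of Ginibre [11], Fröhlich–Park [10] and Regev–Stephens-Davidowitz [22], and on their use for height functions in [2], [15]. The treatment of nearly straight paths is adapted from Aizenman–Burchard [1]. The doubling argument in Section 4.5 is taken from [20].

## 1.2 Notation

We use $\theta:=\beta\phi$, which has covariance $-4g\log|x-y|$ at short distance. The function $\mu$ multiplying $2{:}\cos\theta{:}$ is called the *activity*. We write $\theta(f):=\int\theta\,\mathrm df$, and call $f$ *neutral* if $\int\mathrm df=0$.

On the cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ we use $w=t+ix$, and $\bar\theta(t)$ is the average over $x$. Under $w\mapsto e^w$, the activity $|x|^{\sigma-2\nu}$ on the plane corresponds to $e^{\sigma t}$. The positive constants $c,C,\delta$, and those implicit in $\lesssim$, never depend on $\varepsilon$.

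# 2 Ultraviolet stability

## 2.1 Definitions and setting

Let $\Sigma$ be a sphere, a disk, or a flat torus, cylinder or rectangle, with Dirichlet or Neumann boundary conditions. Without a Dirichlet boundary, the constant mode of $\theta$ is uniform modulo $2\pi$.

By [4], the Green function of the Laplacian, in the continuum or on a square lattice, is $\int_0^\infty\dot C_r\,\mathrm dr/r$. Here $\dot C_r\ge0$ is a function of the Laplacian that decays rapidly above frequency $1/r$, and its kernel has range $O(r)$. We use three regularisations:

- **(S)** discard the scales $r<\varepsilon$, as in Theorems 1.1 and 1.2;
- **(L)** use the nearest-neighbour field on a square lattice of mesh $\varepsilon$;
- **(H)** on a cylinder or torus, mollify the continuum field on scale $\varepsilon$ in the $x$ direction only.

For (L) and (H), absorb the scales below $\varepsilon$ into $[\varepsilon,2\varepsilon]$. Let $\Xi_r$ be the sum of the scales above $r$, normalised so that $\Xi_\varepsilon=\theta$. Let $|\xi|_{x,r}$ be the supremum of $r|\xi(y)-\xi(y')|/(|y-y'|\vee\varepsilon)$ over a ball of radius $Cr$ around $x$. After a fixed change of units, the spectral bounds and Sobolev embedding give the following for $r\le1$.

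1. A Gaussian field with covariance $\dot C_r$ vanishes on the Dirichlet boundary. Its local supremum and its seminorm $|\cdot|_{x,r}$ have uniformly Gaussian tails.
2. The scales in $[s,r]$ have variance at least $4g\log(r/s)-C$ at points farther than $Cr$ from the Dirichlet boundary.
3. The seminorms $|\Xi_1|_{x,1}$ have Gaussian tails. Summed over $n$ unit blocks, they satisfy $\mathbb E\exp(c\sum|\Xi_1|^2_{x,1})\le e^{Cn}$.

Activities are complex, compactly supported, and bounded by a majorant $m$. Either $m$ varies by a bounded factor on unit balls, or it is a multiple of $\operatorname{dist}(x,\{z_j\})^{\sigma-2\nu}$ with $0<\sigma<2\nu$. For a dyadic block $B$ of side $r$ put

$$\lambda(B):=r^{-2g}\int_Bm.$$

This is comparable on neighbouring blocks, and decreases by a factor $\lesssim(r'/r)^\delta$ on subblocks of side $r'$.

We allow finitely many insertions ${:}e^{iq_j\theta(z_j)}{:}$ at interior points. We require that $q_j\in[-\frac12,\frac12]$, or that $m$ is bounded near $z_j$ and $|\Re e(q_j)|<1/2g$. We also allow a complex shift $\theta\to\theta+h$ with bounded gradient and bounded imaginary part. By the Cameron–Martin formula, shifts include real and imaginary exponentials of averages over circles and sides. They also include windings on a torus. The Gaussian expectation of the insertions times $\exp(2\int\mu\,{:}\cos\theta{:})$ is denoted by $Z(\mu)$.

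## 2.2 The flow equation

With $u:=\log(1/r)$, let $v_r=\sum_nv_r^{(n)}$ be the formal power series in $\mu$ solving

$$\partial_uv(x)+\tfrac12\Delta_{\dot C}v(x)+\tfrac12\int\langle\mathrm Dv(x),\dot C\,\mathrm Dv(y)\rangle\,\mathrm dy=0,\qquad v_\varepsilon(x)=2\mu(x){:}\cos\theta(x){:}.\tag{2.1}$$

Then $\exp\int v_r$ is the conditional expectation of the weight given $\Xi_r$. The functional $v_r^{(n)}(x)$ is even and entire, and it depends on the field within $Cnr$ of $x$. It is a sum of terms of integer *charge* $e$ with $|e|\le n$, meaning that $F(\xi+a)=e^{iea}F(\xi)$. Put $v^\circ:=v-v|_{\xi=0}$. Let $o_r=\sum_no_r^{(n)}$ solve the linearisation of (2.1) with final value ${:}e^{iq\theta(z)}{:}$.

**Lemma 2.1.** *Let $N_{x,r}(\xi):=\exp(C_n|\xi|_{x,r}+C_n|\Im m\,\xi(x)|)$. For blocks $B$ of side $r$, with $z\in B$ in the second bound,*

$$\int_B\sup_\xi\frac{|v_r^{\circ(n)}(x;\xi)|}{N_{x,r}(\xi)}\mathrm dx\lesssim\lambda(B)^n,\qquad|o_r^{(n)}(\xi)|\lesssim|r^{-2gq^2}e^{iq\xi(z)}|\,\lambda(B)^nN_{z,r}(\xi).$$

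*The bounds are uniform for $g$ in a complex neighbourhood of any compact admissible interval in $(0,1)$, with $g$ replaced by its real part in $\lambda$.*

**Proof.** Let $F=e^{ie\xi(x)}F_0(\xi)$ be local on scale $s$, with $F_0$ of charge zero and bounded by $e^{C|\xi|_{x,s}}$. Let $\zeta$ be the sum of the scales in $[s,r]$, and $C_\zeta$ its covariance. Then

$$\mathbb EF(\xi+\zeta)=e^{ie\xi(x)-e^2C_\zeta(x,x)/2}\,\mathbb EF_0(\xi+\zeta+ieC_\zeta(x,\cdot)).$$

By summing a geometric series, $|\zeta|_{x,s}$ has Gaussian tails and $|C_\zeta(x,\cdot)|_{x,s}\lesssim1$. Away from the Dirichlet boundary we therefore gain the factor $|(s/r)^{2ge^2}|$.

Suppose instead that $e=0$, or that $x$ is within $Cs$ of that boundary. After adding the conjugate term, $G(\xi):=\mathbb EF(\xi+\zeta)$ is even. The function $a\mapsto G(a\xi)$ is $\lesssim e^{C|\xi|_{x,r}}$ on $|a|\le r/s$. Hence $G(\xi)-G(0)$ gains $(s/r)^2$. At intermediate distances, apply the two estimates in succession. In all cases we gain at least $(s/r)^{2g}$ modulo constants. This proves the case $n=1$.

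For $n\ge2$, write the bilinear term of (2.1) as $\mathbb E[\mathrm D_\zeta v(x)\mathrm D_\zeta v(y)]$, where $\zeta$ has covariance $\dot C_s$. Cauchy's estimate and induction bound its integral over a block $B'$ of side $s$ by $\lambda(B')^n$. Since $(s/r)^{2g}\sum_{B'\subset B}\lambda(B')=\lambda(B)$, Duhamel's formula gives the bound

$$\int_\varepsilon^r\Big(\frac sr\Big)^{2g}\sum_{B'\subset B}\lambda(B')^n\frac{\mathrm ds}s\lesssim\lambda(B)^n\int_0^r\Big(\frac sr\Big)^{\delta(n-1)}\frac{\mathrm ds}s.$$

For $o^{(n)}$ the charges are $q+e$. The corresponding exponent of $s/r$ is $\delta n+2g\,\Re e[(q+e)^2-q^2]$. It is positive when $q\in[-\frac12,\frac12]$. When $m$ is bounded we may take $\delta=2\nu$, and for $e\ne0$ the exponent is at least $|e|(2-4g|\Re e(q)|)>0$. Complex $g$ only multiplies the Gaussian fields by a complex constant. □

## 2.3 A stochastic representation

Fix $N$ large, then $\eta$ and $\lambda_*$ small. Call the maximal blocks with $\lambda(B)\le\lambda_*$ *initial*. Let $r_*(x)$ be the side of the initial block containing $x$, and define the counterterm

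$$c_\varepsilon(\mu):=\int v^{(\le N)}_{r_*(x)}(x;0)\,\mathrm dx.$$

We consider only initial blocks and their descendants. While $r$ decreases through the dyadic interval corresponding to $B$, call $B$ *on* until the seminorm of $\Xi_r$ at $B$ first exceeds $\eta\log(1/\lambda(B))$. Call $B$ *bad* if this ever happens. Put

$$Y:=\sum_B\Big(\lambda(B)^{N/2}+\lambda(B)^{1/2}\mathbb 1_{\{B\text{ initial or bad}\}}\Big).$$

**Proposition 2.2.** *There are random variables $\Psi,J_j$, holomorphic in $\mu$, such that*

$$e^{-c_\varepsilon(\mu)}Z(\mu)=\mathbb E\Big[e^\Psi\prod_jJ_j\Big],\qquad|\Psi|\lesssim Y.\tag{2.2}$$

*Changing $\mu$ on a set $A$ changes $\Psi$ by at most a constant times the part of $Y$ near $A$. For fixed $m$ and $p$, and $\lambda_*$ small enough, $\mathbb Ee^{pY}\le e^{C|\operatorname{supp}m|}$ and the $J_j$ have bounded moments.*

**Proof.** Let $W_r$ be the integral of $v_r^{\circ(\le N)}$ over the blocks that are on. Define

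$$X_r=\Xi_r+h+A_r,\qquad\mathrm dA=\dot C\,\mathrm DW(X)\,\mathrm du.$$

By Lemma 2.1 and the choice of $\eta$, a block that is on contributes $O(\lambda(B)^{1/2})$ to $W$ and to its derivatives, as long as $A$ is bounded in supremum and seminorm. These contributions are summable over scales, so $A$ does remain bounded.

For an entire functional $F$, Itô's formula gives

$$\mathbb EF(\theta+h)=\mathbb E\Big[F(X_\varepsilon)\exp\Big(-\int\mathrm DW\,\mathrm d\Xi-\frac12\int\langle\mathrm DW,\dot C\,\mathrm DW\rangle\mathrm du\Big)\Big].$$

This holds although the drift is complex. Take for $F$ the sine–Gordon weight, and eliminate the stochastic integral by Itô's formula for $W(X)$. The exponent then consists of the jumps of $W$, the bare potential on the blocks that are off at the end, and

$$\int\Big(\partial_uW+\tfrac12\Delta_{\dot C}W+\tfrac12\langle\mathrm DW,\dot C\,\mathrm DW\rangle\Big)\mathrm du.$$

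Where all nearby blocks are on, (2.1) reduces the integrand to $-\partial_uv(x;0)$ plus terms of order greater than $N$. The first part produces $c_\varepsilon$, and the second is $O(\lambda(B)^{N/2})$. All other errors, jumps included, occur near initial or bad blocks and are $O(\lambda(B)^{1/2})$. This defines $\Psi$. Locality follows because the ranges are summable over scales and the stopping rule does not involve $\mu$.

For the insertions, add $\eta_jo_r^{(\le N)}$ to $W$, where $\eta_j$ is a formal variable with $\eta_j^2=0$. Set $J_j:=\partial_{\eta_j}\Psi$. The linearised drift equation and Lemma 2.1 give

$$|J_j|\lesssim|r_*^{-2gq_j^2}|\sum_r(r_*/r)^C\,Y_r\,\sup_{r'\ge r}e^{|\Im m\,q_j||X_{r'}(z_j)|}.\tag{2.3}$$

The sum is over dyadic $r\le r_*$, and $Y_r$ is the part of $Y$ of scale $r$ near $z_j$. The exponent $C$ does not depend on $N$. A block is bad with probability at most $\exp(-c\log^2\lambda(B))$, so (2.3) has bounded moments for large $N$.

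Finally, let $G_{B'}$ be the largest seminorm at $B'$ of the increments of $\Xi$ on the scale of $B'$, including $\Xi_1$ for unit blocks. If $B$ is bad, then some ancestor $B'$, $j$ generations higher, has

$$G_{B'}\gtrsim2^j(1+j)^{-2}\log(1/\lambda(B)).$$

There are $4^j$ such descendants of $B'$. The bad blocks attributed to $B'$ therefore contribute at most $o(1)\,G_{B'}^2\mathbb 1\{G_{B'}\ge c\log(1/r')\}$ to $Y$, where $r'$ is the side of $B'$ and $o(1)\to0$ as $\lambda_*\to0$. Different scales are independent, and each scale below one has finite range. Together with property 3, this gives the exponential moment. □

## 2.4 Consequences

**Corollary 2.3. (universality)** *Consider a ratio of products of partition functions $Z(z\mu)$ in which the counterterms cancel, with no insertions or complex shifts in the denominator. For bounded $m$ it converges as $\varepsilon\to0$, locally uniformly in $z\ge0$. The limit is meromorphic in $z$, and its Taylor coefficients are the analytic continuations in $g$ of the corresponding Coulomb integrals at small $g$.*

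*In particular the limit is independent of the regularisation and conformally covariant. For singular $m$ the same holds if $\mu$ is first set to zero near the $z_j$, and these holes are then shrunk.*

**Proof.** By (2.2), the renormalised numerators and denominators are locally bounded families of entire functions. By Jensen's inequality the denominator is bounded below for $z\ge0$. By Lemma 2.1, each Taylor coefficient of the ratio is holomorphic and uniformly bounded in $g$; here $\mu$ and $h$ may depend holomorphically on $g$.

For small $g$, depending on the order, the coefficients converge. This follows from dominated convergence as $\varepsilon\to0$, and from monotone convergence as the holes shrink. Apply Vitali's theorem in $g$ and then in $z$. □

Let $\mathfrak a(A)$ be the sum of $\lambda(B)^{1/2}$ over the initial blocks near $A$. The next estimates are uniform in the volume and in the size of the activity.

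**Corollary 2.4. (local estimates)** *Let $\mu\ge0$ and $h=0$.*

1. *If $\mu'$ is real, supported in $A$ and $|\mu'|\le m$, then $F(\eta):=\log Z(\mu+\eta\mu')-c_\varepsilon(\mu+\eta\mu')$ satisfies $|F'(0)|\lesssim\mathfrak a(A)$ and $F''(0)\gtrsim-\mathfrak a(A)$.*
2. *The expectation of a product of insertions with real charges, at fixed distinct points, is $\lesssim\prod_jr_*(z_j)^{-2gq_j^2}$. For one insertion of complex charge it is $\lesssim|r_*^{-2gq^2}|\langle e^{C|\Xi_{r_*}(z)|}\rangle^{1/2}$.*
3. *On the cylinder, let $\mu=\mu(t)$, possibly complex, satisfy $|\partial_t^j\mu|\lesssim m\,r_*^{-j}$ for $j\le2$, apart from isolated kinks. Then $c_\varepsilon(\mu)=\int c_\varepsilon^0(\mu(t))\mathrm dt$, where $c_\varepsilon^0$ is the counterterm per unit length at constant activity, up to local errors $O(\lambda(B)^{1/2})$ per initial block.*

**Proof.** Under the probability measure $\mathbb E_*\propto e^\Psi\mathbb E$, the process $X$ has the law of $\Xi$ tilted by the sine–Gordon weight. The Coulomb gas expansion has nonnegative terms, and a real shift only inserts phases. Hence every linear functional of $X$ has exponential moments bounded by the Gaussian ones. Since $A$ is bounded, blocks are still bad with probability at most $\exp(-c\log^2\lambda(B))$.

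Now $F'=\mathbb E_*\partial_\eta\Psi$ and $F''\ge\mathbb E_*\partial_\eta^2\Psi$. Cauchy's estimate and locality give item 1, and (2.3) gives item 2.

For item 3, the contribution to $c_\varepsilon$ of a block of side $r$ is holomorphic in $\mu$ and $O(\lambda(B))$. Expand $\mu$ around the root point. The term linear in $\partial_t\mu$ vanishes by the symmetry $t\to-t$. The error is thus $\lambda(B)(r/r_*)^2$, or $\lambda(B)r/r_*$ next to a kink. Both are summable. □

# 3 The reflection identity

## 3.1 Duality of Coulomb integrals

In this subsection $\mathrm dx$ is Lebesgue measure on $\mathbb C$ divided by $\pi$, and $\Delta$ is the Vandermonde product.

**Lemma 3.1. ([3])** *Let $w_j$ be $n+m+2$ distinct points of the Riemann sphere, and let $a_j\in(0,1)$ with $\sum a_j=n+1$. Omitting distances to $\infty$,*

$$\frac1{n!}\int_{\mathbb C^n}|\Delta(x)|^2\prod_{i,j}|x_i-w_j|^{-2a_j}\mathrm dx=\prod_j\gamma(1-a_j)\prod_{i<j}|w_i-w_j|^{2-2a_i-2a_j}\frac1{m!}\int_{\mathbb C^m}|\Delta(y)|^2\prod_{i,j}|y_i-w_j|^{2a_j-2}\mathrm dy.$$

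**Proof.** By Möbius covariance assume all $w_j$ finite. The left side is the integral of $\prod|f(w_j)|^{-2a_j}$ over monic polynomials $f$ of degree $n$. Insert $|f|^{-2a}=\Gamma(a)^{-1}\int s^{a-1}e^{-s|f|^2}\mathrm ds$. Gaussian integration and the Cauchy–Binet formula turn it into

$$\prod_j\Gamma(a_j)^{-1}\int\frac{\prod_js_j^{a_j}}{D_n(s)}\prod_j\frac{\mathrm ds_j}{s_j},\qquad D_n(s):=\sum_{|I|=n+1}|\Delta(w_I)|^2\prod_{j\in I}s_j,$$

where the integral is taken modulo dilations. With $s_j':=s_j^{-1}\prod_{i\ne j}|w_i-w_j|^{-2}$ we have $D_n(s)=|\Delta(w)|^2D_m(s')\prod s_j$. Substituting gives the right side. □

For $z\in(\mathbb C\setminus\{0\})^N$ define

$$J_{n,N}(p):=\frac1{n!}\int_{\mathbb C^n}|\Delta(x)|^{4g}\prod_{i,a}|x_i-z_a|^{-2g}\prod_i|x_i|^{2p-2}\,\mathrm dx.$$

**Lemma 3.2.** *Let $n=\lceil N/2\rceil$, $0<p<g$ and $(N+2)g<1$. Then*

$$J_{n,N}(p)=K_N(p)\prod_a|z_a|^{2(p-g)}J_{N-n,N}(2g-p),$$

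*where $K_N=1$ for even $N$, and $K_N(p)=\gamma(p)\gamma(g-p)/\gamma(g)$ for odd $N$.*

**Proof.** Put $m:=N-n$, and define for functions $F$ of $N-1$ variables

$$\mathsf R_\alpha F(z):=|\Delta(z)|^{2-4g}\prod_a|z_a|^{2(\alpha-g)}\frac1{(N-1)!}\int|\Delta(w)|^2\prod_{i,a}|w_i-z_a|^{2g-2}\prod_i|w_i|^{-2\alpha}F(w)\,\mathrm dw.$$

Lemma 3.1, with no dual variables, gives

$$|\Delta(x)|^{4g-2}=\frac{\gamma(ng)}{\gamma(g)^n(n-1)!}\int_{\mathbb C^{n-1}}|\Delta(y)|^2\prod|y_i-x_j|^{2g-2}\mathrm dy.$$

Insert this in $J_{n,N}$, and apply Lemma 3.1 to the $x$-integral with the points $y,z,0,\infty$. The result is

$$J_{n,N}(p)=\gamma(ng)\gamma(g)^{-N-1}\gamma(p)\gamma((m+1)g-p)\,\mathsf R_pJ_{n-1,N-1}(p+g).\tag{3.1}$$

In $\mathsf R_0J_{m,N-1}(g-p)$, apply Lemma 3.1 to the $w$-integral with the points $z,x,\infty$. This produces $m$ variables $y$. Apply it again to the $x$-integral with the points $y,0,\infty$, to obtain

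$$\mathsf R_0J_{m,N-1}(g-p)=\frac{\gamma(g)^N\gamma(g-p)}{\gamma(ng)\gamma((m+1)g-p)}\prod_a|z_a|^{-2g}J_{m,N}(2g-p).\tag{3.2}$$

All integrands are positive, and all exponents lie in the range of Lemma 3.1.

Since $m=\lceil(N-1)/2\rceil$, the induction hypothesis reads

$$J_{m,N-1}(g-p)=K_{N-1}(g-p)\prod|w_i|^{-2p}J_{n-1,N-1}(p+g).$$

With (3.1) and (3.2), this proves the claim with $K_N(p)K_{N-1}(g-p)=\gamma(p)\gamma(g-p)/\gamma(g)$ and $K_0=1$. □

By continuity the lemma also holds when the $z_a$ coincide in pairs.

## 3.2 The double cone

On the cylinder take $\mu(t)=\Lambda e^{\sigma t}$ for $t\le0$ and $\mu(t)=\Lambda e^{-\sigma't}$ for $t\ge0$. Put

$$\kappa:=\sigma/4g,\qquad\kappa':=\sigma'/4g,\qquad V_k^\pm:=\lim_{T\to\infty}e^{2gk^2T}e^{ik\bar\theta(\pm T)}.$$

The $V_k^\pm$ are insertions at the poles of the sphere. For $O=1$ or $O={:}e^{-i\theta(0)/2}{:}$, Corollary 2.3 defines

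$$\mathcal Z_O(P,P'):=\big\langle V^-_{P-\kappa}\,e^{i(\kappa+\kappa')\bar\theta(0)}\,O\,V^+_{-P'-\kappa'}\big\rangle.$$

We assume throughout that the charges at the poles lie in $(-\frac12,\frac12)$.

**Proposition 3.3.** *For all $g\in(0,1)$ and $\Lambda>0$ we have $\mathcal Z_1(P,P)=\mathcal Z_1(-P,-P)$. For $O={:}e^{-i\theta(0)/2}{:}$ and $0<P<\frac12$,*

$$\mathcal Z_O(-P,\tfrac12-P)=\Lambda\,\pi\gamma(1-g)\gamma(2gP)\gamma(g-2gP)\,\mathcal Z_O(P,P-\tfrac12).$$

**Proof.** Keep $\kappa,\kappa'$ fixed as $g$ varies. By Corollary 2.3 it suffices to compare the numerators at each order in $\Lambda$, for small $g$.

Charges $e,e'$ at $w,w'$ interact through $|2\sinh\frac{w-w'}2|^{4gee'}$. The poles and the ring at $t=0$ give a charge $e$ the factor $(\mu(t)/\Lambda)^{-e}e^{2g\upsilon et}$, where $\upsilon:=P+P'$. A positive particle therefore has weight $\Lambda e^{2g\upsilon t}$ on the whole cylinder. The total point charge is $P'-P$.

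Fix the negative particles, and regard each as two coinciding charges $-\frac12$. Together with $O$, this gives $N$ half-charges at points $z_a$. In the coordinate $e^w$, the integral over $n$ positive particles, including all factors that depend on $\upsilon$, is

$$(\pi\Lambda)^n\prod_a|z_a|^{g(n-\upsilon)}J_{n,N}\big(g(\upsilon+N/2-n+1)\big).$$

The substitution $(n,\upsilon)\to(N-n,-\upsilon)$ is the one in Lemma 3.2. Even $N$ gives the first identity. Odd $N$, with $p=g(1-2P)$, gives the second. □

# 4 Screening on large cylinders

We use regularisation (L) until the end of this section. The mesh is always taken to zero before other limits.

## 4.1 Correlation inequalities

Call an even weight $W$ *Ginibre* if $W(u+v)W(u-v)$ is a positive semidefinite kernel. Centred Gaussians, $e^{z\cos\theta}$ with $z\ge0$, Dirac masses at zero and periodic combs are Ginibre. The class is closed under products, linear substitutions, marginals and limits. Periodic weights are normalised on a fundamental domain, or equivalently obtained by removing a weak mass. Put

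$$\chi(f):=\mathbb E\cos\theta(f),\qquad M(f):=\mathbb Ee^{\theta(f)}.$$

**Lemma 4.1.** *For Ginibre weights the following hold.*

1. *Multiplication by a nonnegative positive definite function decreases $M$. It increases the expectation of every positive definite function.*
2. *If $W=\prod W_i\circ A_i$ with $A_i$ linear, then $M(\sum A_i^*f_i)\le\prod M_{W_i}(f_i)$ and $\chi(\sum A_i^*f_i)\ge\prod\chi_{W_i}(f_i)$.*
3. *$\chi(f+h)\chi(f-h)\ge\chi(f)^2\chi(h)^2$. Also $\chi(f)\ge e^{-\operatorname{Var}\theta(f)/2}$ and $M(f)\ge e^{\operatorname{Var}\theta(f)/2}$.*

**Proof.** Write two independent copies as $u\pm v$. The covariance of $\cos\theta(f)$ and $\cos\theta(h)$ is $2\mathbb E[F(u)F(v)]\ge0$, with $F(u)=\sin u(f)\sin u(h)$. Replacing the first cosine by $\cosh$ reverses the sign. This gives item 1. For item 2, start from the product measure and impose the linear constraints by Dirac masses.

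The first inequality of item 3 is Cauchy–Schwarz for $\mathbb E[\cos u(f+h)\cos v(f-h)]$. It gives $\chi(2f)\ge\chi(f)^4$, and likewise $M(2f)\ge M(f)^4$. Iterate these towards $f=0$. □

## 4.2 Rigidity

Consider a square of side $R$ with free boundary and activity one. Let $X=(X_1,\dots,X_4)$ be the averages over its sides, lifted so that $|X_1|\le\pi$. Their law converges as $\varepsilon\to0$, by Corollary 2.3.

**Lemma 4.2.** *As $R\to\infty$ dyadically, $\operatorname{Var}(X_i-X_j)\to0$. Along a subsequence, $X\to0$ in law.*

**Proof.** On a fixed square, $\chi(X_1)$ is analytic in the activity, with positive first Taylor coefficient. By scaling and monotonicity, $\chi(X_1)\ge c$ for all large $R$.

Let $D$ be the difference of the averages over the short sides of a $TR\times R$ rectangle. Let $v_T(R)$ and $M_R$ be its variance and moment generating function. Subdividing into $N^2$ similar rectangles, Lemma 4.1 gives

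$$M_{NR}(s)\le M_R(s/N)^{N^2}.$$

The edges between the pieces contribute a Gaussian variance $O(\varepsilon)$. Thus $v_T(R)$ decreases to a limit $v_T$, and $\limsup_RM_R(s)\le e^{s^2v_T/2}$. Item 3 gives the opposite inequality, so $D$ is asymptotically Gaussian.

Using the two end squares, $\chi(D)\ge c^2$. Hence $v_T\le C$ for all $T\ge2$. Cutting a square into $T$ parallel strips gives $v_1\le v_T/T$, so $v_1=0$. Approximating by piecewise constant vector fields, it follows that $\operatorname{Var}\int j\cdot\nabla\theta\to0$ for every fixed $j\in L^2$, rescaled to the square. This proves the first claim.

Let $\omega_R$ be the law of $X_1$ modulo $2\pi$. Its Fourier coefficients $w_n(R)$ are nonnegative. Choose a subsequence realising $\limsup_R\sum_ne^{-n^2/2}w_n(R)^2$, along which $\omega_R\to\omega$ and $\omega_{2R}\to\omega'$. Monotonicity and the first claim give $w_n'\ge w_n$. By the choice of subsequence, $\omega'=\omega$.

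Put $U(\theta):=\sum_ne^{-n^2/2}w_n\cos n\theta$. Inside the square of side $2R$, keep only two adjacent squares of side $R$ and a unit Gaussian link between their facing averages. In the limit,

$$w_n\ge\int\cos(n\theta)\,U\,\mathrm d\omega\Big/\int U\,\mathrm d\omega.$$

Summing against $e^{-n^2/2}w_n$ gives $(\int U\,\mathrm d\omega)^2\ge\int U^2\mathrm d\omega$. So $U$ is constant on the support of $\omega$. This support contains zero, since $w_n\ge0$. As $w_1\ge c$, zero is the unique maximum of $U$. Hence $\omega=\delta_0$. □

## 4.3 A contour estimate

Consider a rectangle of unit squares $Q$ with bounded aspect ratio. Let $\|f\|^2$ be the sum of the squared dual $H^1(Q)$ norms of the restrictions of $f$.

**Lemma 4.3.** *For every $t_0$ there is $\mu_0$ with the following property. Suppose the activity on the rectangle is at least $\mu_0$, and allow any further Ginibre factors. If $f$ is neutral and $\sum_{Q\in\text{column}}|f(Q)|\le t_0$ for every column, then $M(f)\le e^{C\|f\|^2}$. If $f$ has total mass one, then $1-\chi(f)\lesssim\|f\|^2$.*

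In particular $\operatorname{Var}\theta(f)\lesssim\|f\|^2$ for all neutral $f$. Rows may be used in place of columns.

**Proof.** By scaling, choose $\mu_0$ to correspond to a large $R$ from Lemma 4.2. By Lemma 4.1 we may keep only the weights of the squares and, for each interior side $S$, the link

$$\int\mathsf n(\psi_S-\theta_S^+)\,\mathsf n(\psi_S-\theta_S^-)\,\mathrm d\psi_S.$$

Here $\theta_S^\pm$ are the facing averages, and $\mathsf n$ is the centred Gaussian density of variance $1/b$. For small $\varepsilon$ the lattice edges dominate this link.

Choose an interior side $S(Q)$ of each square. The variable $\theta(f)-\sum f(Q)\psi_{S(Q)}$ is a sum of neutral functionals of single squares and of multiples of $\psi_S-\theta_S^\pm$. Its exponential moment is at most $e^{C\|f\|^2}$, by Gaussian domination.

The weight of $\psi$ is $\sum_h\prod_QU(\psi_{\partial Q}-2\pi h_Q)$, with integer heights $h_Q$. The density $U$ is that of $X$ plus the Gaussian noise. Since $X$ is symmetric,

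$$U=\mathbb E[e^{-b|X|^2/2}]\prod\mathsf n+U',\qquad U'\ge0.$$

By Lemma 4.2 and Gaussian domination, $U'\to0$ in every exponentially weighted $L^2$ space as $R\to\infty$.

Expand the product. Call a side *active* if it borders a square carrying $U'$, or if $h$ jumps across it. Inactive sides carry independent Gaussians. The connected components $\Gamma$ of active sides, together with their jumps and the variables $\psi_S-2\pi h_Q$, form a hard-core gas. Its weight $w(\mathrm d\Gamma)$ is nonnegative and invariant under reversing all signs in $\Gamma$. Put

$$|\Gamma|:=\sum_{S\in\Gamma}\Big(1+\sum_{Q\sim S}|\psi_S-2\pi h_Q|\Big).$$

A jump $j$ between two Gaussian squares costs $e^{-b\pi^2j^2}$. Each $\psi_S$ occurs in two factors, so Cauchy–Schwarz bounds each factor $U'$ by its weighted $L^2$ norm. For any $A$, taking first $b$ and then $R$ large therefore gives $\int_{\Gamma\ni S}e^{A|\Gamma|}w(\mathrm d\Gamma)\le1$.

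The jumps of $\Gamma$ are the gradient of an integer function $h_\Gamma$. Normalise it to have median zero, breaking ties symmetrically. Then $h_*:=h-\sum h_\Gamma$ is constant, and $\sum f(Q)(\psi_{S(Q)}-2\pi h_*)$ is a Gaussian plus a sum of contributions $Y_\Gamma$.

Each set $\{\pm h_\Gamma\ge j\}$, $j\ge1$, covers at most half of the rectangle. The number of columns it meets is thus bounded by a constant times its perimeter. Consequently

$$|Y_\Gamma|\lesssim t_0|\Gamma|,\qquad Y_\Gamma^2\lesssim|\Gamma|^4\sum_{\operatorname{dist}(Q,\Gamma)\lesssim|\Gamma|}f(Q)^2.$$

Averaging the signs and dropping the hard core,

$$\mathbb Ee^{\sum Y_\Gamma}\le\exp\int(\cosh Y_\Gamma-1)\,w(\mathrm d\Gamma)\le e^{C\|f\|^2}.$$

By Cauchy–Schwarz, the same bound holds for $\theta(f)-2\pi h_*\int\mathrm df$. Both claims follow. □

## 4.4 Sign clusters

Take $t_0=1$ and a constant activity in $[\mu_0,2\mu_0]$. Work on the torus $T\times L$ with integer sides, $L/2\le T\le2L$, and no windings.

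Interpolate the field along edges by Brownian bridges. *Clusters* are the components of $\{\theta\ne0\}$, and $m_C(f):=\int_C|\theta|\,\mathrm df$. We use three standard facts about ferromagnets with even single-site weights [16], [18].

- Given $|\theta|$ and the clusters, their signs are independent and uniform.
- Given the exterior of a box, the unsigned configuration inside is positively associated and increasing in the boundary condition. In particular it dominates the one with zero boundary values.
- After exploring some clusters, the remainder has the law of the model with $\theta=0$ on them, times further Gaussian factors.

**Lemma 4.4.** *There is $r_0>0$ such that, for concentric squares $B\subset B'$ of sides $r_0$ and $9r_0$, the following increasing event has probability at least $c$ under any boundary condition: $B'$ contains a circuit around $B$ whose cluster within $B'$ has mass $\int|\theta|\ge c$.*

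**Proof.** Take a small rectangle with zero boundary values, and indicator functions $f,f'$ of squares at its two ends. By scaling and Corollary 2.3, the covariance is close to the Gaussian one. Thus $\mathbb E\sum_Cm_C(f)m_C(f')\ge c$. The second moment of this sum is $\lesssim\mathbb E\theta(f+f')^4\le C$.

With positive probability, the clusters crossing the rectangle therefore have total mass at least $c$. Combine four such rectangles into a frame by positive association. □

We use the lemma in the following way. If an increasing event forces a cluster to cross from $B$ to $\partial B'$, then conditionally on that event the cluster has expected mass at least $c$ in $B'$. The same holds with an increasing weight. We call this the *mass bound*.

The field on the torus is defined only modulo $2\pi$, so we must select a well. Let $n:=\lfloor L/40\rfloor$, and let $f$ be the uniform probability on $\{5n\le t\le6n\}$. Normalise the infinite measure $\mathfrak m$ on real fields so that its restriction $\mathbb P$ to $\{|\theta(f)|\le\pi\}$ is a probability. By Lemma 4.3,

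$$\mathbb E\theta(f)^2\lesssim L^{-2}.\tag{4.1}$$

Consider the components of $\{\theta\ne0\}$ within the band $D:=\{2n\le t\le9n\}$, merging all those that touch $\partial D$. Let $\mathcal W_A$ be the event that their masses satisfy $\sum m(f)^2\le A^2/L^2$. It depends only on the unsigned configuration in $D$.

**Lemma 4.5.** $\limsup_L\mathbb P(\mathcal W_A^c)\lesssim1/A$.

**Proof.** Explore the clusters touching $\{t=4n\}$ in order, stopping after the first one that reaches $t=3n$ or $t=5n$. Call it $C_1$, and put $m:=m_{C_1}(f)$, with $m=0$ if there is none. No earlier cluster meets the support of $f$.

The remaining field $\theta^0$ vanishes either on the whole slice, or on a path crossing $n$ columns inside $\{3n\le t\le5n\}$. This set carries a probability $\varrho$ with $\|\varrho\|^2\lesssim1/L$ and with row or column sums $O(1/L)$. Apply Lemma 4.3 to multiples of $f-\varrho$. It gives $|\theta^0(f)|\le\pi$ up to exponentially small tails, and then $\mathbb E\theta^0(f)^2\lesssim L^{-2}$ as in (4.1). Consequently $\mathbb E\theta^0(\mathbb 1_D)^2\lesssim L^2$.

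The same estimates hold for the model pinned only on the slice or path, which dominates the remainder. In that model, a cluster joining the support of $f$ to $\partial D$ meets at least $cL$ blocks in $\{2n<t<3n\}\cup\{8n<t<9n\}$. By the mass bound, the expected total $f$-mass of such clusters is

$$\lesssim L^{-1}\mathbb E\sum_Cm_C(f)m_C(\mathbb 1_D)=L^{-1}\mathbb E[\theta^0(f)\theta^0(\mathbb 1_D)]\lesssim L^{-1}.$$

So if $m\le A/2L$, the conditional probability of $\mathcal W_A^c$ is $O(1/A)$. These explorations have $\mathfrak m$-measure $1+o(1)$.

It remains to treat larger $m$, using $\theta(f)=\pm m+\theta^0(f)$. If $A/2L<m<2\pi-1$, then with conditional probability at least $1/3$ the value $\theta(f)$ lies in $[A/4L,2\pi-\frac12]$. By (4.1) this case has $\mathfrak m$-measure $O(A^{-2})$.

Similarly, for $j\ge1$, the event $m\in[2\pi j-1,2\pi(j+1)-1)$ has bounded $\mathfrak m$-measure. On it, $|\theta(f)|\le\pi$ has conditional probability $O(j^{-2}L^{-2})$. □

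**Proposition 4.6.** *The $\mathbb P$-probability that a cluster joins $\{t=0\}$ to $\{|t|=n\}$ tends to zero as $L\to\infty$.*

**Proof.** Fix $A$, and let $\mathfrak p$ be the restriction of $\mathfrak m$ to $\mathcal W_A$. It is symmetric under cluster flips, and the mass bound holds outside $D$. Given the unsigned configuration, $\theta(f)$ is a Rademacher sum of variance at most $A^2/L^2$. So $\mathfrak p$ has bounded total mass.

For a test function $h\ge0$, split $\theta(h)$ into its neutral part and $\theta(f)\int h$. Cauchy–Schwarz in each well and Lemma 4.3 give

$$\int\theta(h)^2\mathrm d\mathfrak p\lesssim\|h\|^2,\qquad\int e^{\theta(h)}\mathrm d\mathfrak p\lesssim e^{C\|h\|^2},\tag{4.2}$$

the second for column sums at most $c$. By Lemma 4.5 it suffices to prove the claim for $\mathfrak p$.

*Clusters meeting many squares.* Apply the mass bound at two blocks, and (4.2) to the indicator of $\{|t|\le n+1\}$. The expected number of pairs of unit squares in $\{|t|\le n\}$ that meet a common cluster is then $O(L^2)$. So a cluster meets more than $A_1L$ of these squares with measure $O(A_1^{-2})$. We fix a large $A_1$ and discard this event.

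*Finding a tube.* A crossing cluster now contains a path of at most $A_1L$ unit squares. Lift it to the plane and mark its first visit to each column. Let $\ell(w)$ be the length of the polygon through the marks whose abscissae are multiples of $w$. Let $b$ be a large integer. Along $w=b^j$ the length decreases, so for some $1\le j\le b^2$,

$$\ell(w)-\ell(bw)\lesssim A_1L/b^2.$$

On at least half of the intervals of length $bw$, the finer polygon therefore has length $O(A_1bw)$ and exceeds its chord by $O(A_1w/b)$. Its vertices then lie within distance $O(A_1w)$ of the chord, and within vertical distance $O(A_1^2w)$.

Round the endpoints of the chords to multiples of $w$. Let $\mathcal T$ be the union of the vertical neighbourhoods, of width $CA_1^2w$, of these selected chords. Near each fine vertex the cluster meets $cw$ squares, so it meets at least $cL$ squares of $\mathcal T$. Since the endpoints have total variation $O(A_1L)$, the number of possible tubes at scale $w$ is at most

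$$L\exp\Big(\frac{CL\log(A_1b)}{bw}\Big).\tag{4.3}$$

*The cost of a tube.* Fix $\mathcal T$ and a block $B_0$. Define a measure on marked clusters by $[F]:=\int\sum_Cm_C(\mathbb 1_{B_0'})F(C)\,\mathrm d\mathfrak p$. Let $\mathcal A$ be the increasing event that the marked cluster meets $cL$ squares of $\mathcal T$. By the mass bound, the measure of the event that such a cluster exists and meets $B_0$ is $O([\mathbb 1_{\mathcal A}])$.

Let $h$ equal $s$ on a unit neighbourhood of $\mathcal T$, and zero elsewhere. The mass bound also gives $[m(h)\mathbb 1_{\mathcal A}]\ge csL[\mathbb 1_{\mathcal A}]$. By Jensen's inequality, sign symmetry and (4.2),

$$[\mathbb 1_{\mathcal A}]\sinh(csL)\le[\sinh m(h)]\le\int\theta(\mathbb 1_{B_0'})e^{\theta(h)}\mathrm d\mathfrak p\lesssim e^{Cs^2A_1^2wL}.$$

Choose $s=c'/(A_1^2w)$ with $c'$ small. Then $[\mathbb 1_{\mathcal A}]\lesssim\exp(-c''L/(A_1^2w))$. For $b$ large this beats (4.3) and the $O(L^2)$ choices of $B_0$. Let $L\to\infty$, and then $A_1\to\infty$. □

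## 4.5 The spectral gap

In regularisation (H), let $H_k(\mu)$ be the Hamiltonian on the circle of length $2\pi$ with constant activity $\mu$. It acts on functions with $F(\theta+2\pi)=e^{2\pi ik}F(\theta)$. Let $E_k(\mu)$ and $\Omega_k(\mu)$ be its lowest eigenvalue and eigenvector. The free zero mode has energies $2g(k+j)^2$, $j\in\mathbb Z$, and $E_k\ge E_0$ by positivity. Let $\mathsf D_k$ be the Dirichlet boundary state. From now on $L\asymp\mu^{1/2\nu}$ is the circumference in the units of Section 4.4.

**Proposition 4.7.** *For large $\mu$, all real $k$, and $\varepsilon$ small enough locally uniformly in $\mu$,*

$$E_k-E_0\le e^{-cL},\qquad\operatorname{Tr}e^{-\pi(H_k-E_0)}\le1+e^{-cL}.$$

*Moreover, up to a relative error that vanishes as $\mu\to\infty$, the vector $e^{-\pi H_k/2}\mathsf D_k$ is a multiple of $\Omega_k$ whose norm does not depend on $k$.*

**Proof.** Let $Z(T,L)$ be the lattice torus partition function summed over windings in both directions, and $Z_0$ its part without windings. Then $Z=\operatorname{Tr}\mathcal K^T$ for a positive semidefinite transfer operator $\mathcal K$. A winding number is the average of a gradient. Cutting into large squares, Lemmas 4.1 and 4.2 show that its variance tends to zero. So $Z/Z_0\to1$.

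Let $z(T)$ be the partition function of the cylinder with zero values at both ends. Under $\mathfrak m$, the density at zero of the field on $\{t=T/2\}$ is $z(T)/Z_0$. Explore all clusters touching $\{t=0\}$. When none reaches $|t|=n$, Lemma 4.1 bounds the conditional density below by $z(T/2)^2/z(T)$. Proposition 4.6 thus gives

$$Z_0(T,L)\le(1+o(1))\big(z(T)/z(T/2)\big)^2\le(1+o(1))\|\mathcal K\|^T.\tag{4.4}$$

The last step holds because $z$ is the moment sequence of a positive measure on $[0,\|\mathcal K\|]$. Hence

$$\Delta(T,L):=2\log Z(T,L)-\log Z(2T,L)\longrightarrow0.$$

We now use the doubling argument of [20]. The spectral theorem gives $\Delta\ge0$, and $\Delta(2T,L)\le3\Delta(T,L)^2$ when $\Delta(T,L)$ is small. The symmetry of $Z$ gives

$$\Delta(T,2L)=2\Delta(T,L)-2\Delta(L,T)+\Delta(L,2T).$$

For $d(L):=\Delta(L,2L)$, these imply $\Delta(L,4L)\le3d(L)$ and $d(2L)\le27d(L)^2$. Starting from a fixed large scale, we obtain $d(L)\le e^{-cL}$.

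For $T\ge L/2$, all eigenvalues but the largest therefore have relative weight $O(e^{-cL})$. The largest has no spatial winding. By symmetry, temporal windings also have relative weight $O(e^{-cL})$ for $T=L/2$ and $T=L$.

The twisted trace is $\sum_{\mathsf w}e^{2\pi ik\mathsf w}Z_{\mathsf w}$, summed over temporal windings $\mathsf w$. The ratios of free partition functions converge by their explicit product formulas. Corollary 2.3 transfers the estimates to (H), and yields

$$\operatorname{Tr}e^{-T(H_k-E_0)}=1+O(e^{-cL}),\qquad T\in\{\pi,2\pi\}.$$

This proves the first assertion.

In the same way, (4.4) gives $z(2\pi)/z(\pi)\ge(1-o(1))e^{-\pi E_0}$. Windings between the two Dirichlet ends are negligible, by the same cutting argument as above. Hence $\langle\mathsf D_k,e^{-TH_k}\mathsf D_k\rangle=(1+o(1))z(T)$ for $T\in\{\pi,2\pi\}$. Together with the gap, this proves the second assertion. □

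# 5 Vertex fields on cones

We work in regularisation (H). Fix $\tau_0>0$, on which constants may depend.

## 5.1 Radial evolution

For a profile $\mu(t)$, let $U_k$ be the evolution generated by $H_k(\mu(t))-E_0(\mu(t))$. For $|k|<\frac12$ and $\Re e(\tau)>0$, let $\psi_k(s;\tau)$ solve

$$\partial_s\psi_k=-\tau\,(H_k-E_0)(e^s)\,\psi_k.$$

It starts at $s_{\min}$ from $e^{-2gk^2\tau s_{\min}}$ times the free ground state. The activity is switched on linearly during $[s_{\min},s_{\min}+1]$. For $\tau=1/\sigma$, this is the cone with activity $e^{\sigma t}$, $t=\tau s$, and a vertex field at its tip.

We always let $\varepsilon\to0$, then $s_{\min}\to-\infty$, and only then $s\to\infty$. We write $L=e^{s/2\nu}$.

**Lemma 5.1.**

1. *$\|\psi_k(s;\tau)\|\le e^{C\Re e(\tau)}$.*
2. *Let $\mu(t)$ be large, with $|\partial_t\log\mu|\le C$ and at most two intervals of monotonicity. If $\log\mu$ has total variation $\ell$, then $\langle\Omega_0,U_0\Omega_0\rangle\ge e^{-C(1+\ell)}$, the ground states being those at the two ends.*
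3. *For real $\tau\ge\tau_0$ and large $L$, $\|\psi_0(s;\tau)\|\ge e^{-C\tau}L^{-C}$.*

**Proof.** *Item 1.* By Proposition 2.2 and Schwarz's lemma, renormalised traces at time $T$ and small $\mu$ differ from the free ones by $O(\mu e^{CT})$. Use the times $T$ and $2T$, with $T$ a small multiple of $\log(1/\mu)$. Since the free ground state is simple, $E_k-E_0=2gk^2+O(\mu^\delta)$. Now integrate $\|e^{-\tau(H_k-E_0)}\|=e^{-\Re e(\tau)(E_k-E_0)}$, using $E_k\ge E_0$ for $s\ge0$.

*Item 2.* Put $K:=H_0-E_0$ and $\Omega:=\Omega_0$. Let $\psi>0$ solve $\dot\psi=-K\psi$ starting from $\Omega$, and put $u:=\log(\psi/\Omega)$. The ground state transform of $K$ is a diffusion generator, so

$$\frac{\mathrm d}{\mathrm dt}\langle\Omega,\Omega u\rangle=2\langle\dot\Omega,\Omega u\rangle+\langle\Omega u,K\Omega u\rangle\ge-\langle\dot\Omega,K^{-1}\dot\Omega\rangle.$$

By Jensen's inequality, $\log\langle\Omega,\psi\rangle\ge\langle\Omega,\Omega u\rangle$. It therefore suffices to show that

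$$a(s):=\langle\partial_s\Omega,K^{-1}\partial_s\Omega\rangle=\int E^{-3}\mathrm d\varsigma(E)$$

has bounded integral over unit intervals of $s=\log\mu$. Here $\varsigma$ is the spectral measure of $K$ in the vector $(\partial_sK)\Omega$.

The response at frequency $\omega$ is $S(\omega):=2\int E(E^2+\omega^2)^{-1}\mathrm d\varsigma$. By the gap, $a\lesssim L^{-2}(S(0)-S(L))$. Apply Corollary 2.4 on a long torus, where $\mathfrak a\asymp L^2$ per unit length. The perturbation $\mu(1+\eta\cos Lt)$ gives

$$S(L)\ge\mu^2(c_\varepsilon^0)''(\mu)-CL^2.$$

Constant perturbations give $\mu|(E_0+c_\varepsilon^0)'|\lesssim L^2$. Since $S(0)=-\mu^2E_0''$, the integral of $S(0)-S(L)$ over a unit interval of $s$ is $O(L^2)$.

*Item 3.* For a compactly supported profile put $\mathcal N(\mu):=Z(\mu)\exp\int E_0(\mu(t))\mathrm dt$. This is a matrix element of $U_0$, so $\mathcal N\le1$. The square $\|\psi_0\|^2$ is $\mathcal N$ for the symmetric double cone.

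Fix a large level $\mu_1$. By Corollary 2.4, $E_0+c_\varepsilon^0=O(\mu^{1/2})$ below this level. By the same corollary, changing a Lipschitz profile below this level, on a set $A$, changes $\log\mathcal N$ by $O(\mathfrak a(A))$. We may thus replace the two tails of the double cone below $\mu_1$ by ramps of unit length, at a cost $e^{C\tau}$. Call the resulting profile $\mu_{\rm mid}$.

Compare it with the profile $\mu'$ in which the tails are replaced by long plateaus at level $\mu_1$, followed by ramps. Remove the activity of $\mu'$ on two windows, so as to separate $\mu_{\rm mid}$ from the two plateaus. This costs a bounded factor.

The Gaussian law on the two sides of such a window has bounded density with respect to the product law obtained by a Neumann cut in its middle. Indeed, gluing adds a nonnegative trace class form. By Lemma 4.1, a Neumann cut only decreases $Z$. Therefore

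$$\mathcal N(\mu')\lesssim\mathcal N(\mu_{\rm mid})\,\mathcal N(\text{plateau})^2.$$

Let the plateaus become infinite at fixed $\varepsilon$. Then $\mathcal N(\text{plateau})\to p\in(0,1]$, and $\mathcal N(\mu')\to p\|U_0\Omega_0(\mu_1)\|^2$, where $U_0$ runs from $\mu_1$ up to $e^s$. Item 2 now gives $\mathcal N(\mu_{\rm mid})\ge L^{-C}$. □

## 5.2 Decoupling

Call a *step* the evolution $A_k$ over a time in $[2\pi,4\pi]$, along a profile as in Lemma 5.1(2). Hölder's inequality for Schatten norms, applied to the second exterior power, and Proposition 4.7 give

$$\|A_k\wedge A_k\|_{\rm HS}\le e^{-cL}.\tag{5.1}$$

Let $A$ be a product of boundedly many steps. The ratio $\|A_k\|_{\rm HS}^2/\|A_0\|_{\rm HS}^2$ equals $\mathbb E\cos(2\pi k\mathsf w)$, where $\mathsf w$ is the temporal winding on the doubled torus. Lowering the activity to a constant and using Proposition 4.7,

$$\|A_k\|_{\rm HS}=(1+O(e^{-cL}))\|A_0\|_{\rm HS}.\tag{5.2}$$

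By Lemma 5.1(2), these norms are bounded below. Thus every step has rank one up to an error $O(e^{-cL})$.

**Proposition 5.2.** *For real $\tau=1/\sigma\ge\tau_0$ and $|k|<\frac12$ there is $u_\sigma(k)\in(0,e^{C\tau}]$, even in $k$, such that*

$$\frac{\|\psi_k(s;\tau)\|}{\|\psi_0(s;\tau)\|}=u_\sigma(k)+O(e^{C\tau-cL}).\tag{5.3}$$

*The limit in Theorem 1.2 exists and equals $u_\sigma(k)$.*

**Proof.** The square of the ratio is the expectation of the two tip insertions on the symmetric double cone. It therefore has a continuum limit, by Corollary 2.3.

For consecutive steps $A,A'$ and any vector $x$, the rank one property gives

$$\|A'Ax\|=\frac{\|A'A\|_{\rm HS}}{\|A\|_{\rm HS}}\|Ax\|+O(e^{-cL})\|x\|.$$

By (5.2), the coefficient is independent of $k$ up to $O(e^{-cL})$. By Lemma 5.1, one step changes the ratio in (5.3) by $O(e^{C\tau-cL})$. Summing proves (5.3). The same argument shows that the limit is unaffected if the profile is changed in the last boundedly many steps.

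To see that $u_\sigma(k)>0$, write the difference of circle averages as a sum over slabs of unit length, and use Lemma 4.1(2). A slab of large circumference $L$ contributes at least $e^{-C/L}$, by Lemma 4.3. Every slab contributes at least its Gaussian value.

Let $G$ be the expectation in Theorem 1.2 at finite $R$. Imposing zero values on the equator of the double cone shows that $G\ge\|\psi_k\|/\|\psi_0\|$.

For the converse, raise the activity during the last $6\pi$ units of time before the boundary. Double its logarithmic slope for a time $3\pi$, and then keep it constant. This increases $G$. During the first $5\pi/2$ of the constant part, the state becomes asymptotically parallel to $\Omega_k$. By the last assertion of Proposition 4.7, the new expectation is the ratio of norms times $1+o(1)$. It therefore tends to $u_\sigma(k)$. □

## 5.3 The reflection relations

**Proposition 5.3.** *Let $\kappa=\sigma/4g$ and $|P|+\kappa<\frac12$. The ratio*

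$$r(P):=\frac{u_\sigma(P+\kappa)}{u_\sigma(P-\kappa)}$$

*does not depend on $\sigma$. For $0<P<\frac12$,*

$$r(P)\,r(\tfrac12-P)=\pi\gamma(1-g)\gamma(2gP)\gamma(g-2gP).\tag{5.4}$$

**Proof.** Put $k:=P-\kappa$ and $k':=P'+\kappa'$. Let $\mathsf O$ be the multiplication operator $e^{i(\kappa+\kappa')\bar\theta}O$. Up to a denominator independent of $P,P'$, the expectation $\mathcal Z_O(P,P')$ equals

$$\Lambda^{2gk^2/\sigma+2gk'^2/\sigma'}\langle\psi_{k'}(\log\Lambda;1/\sigma'),\mathsf O\,\psi_k(\log\Lambda;1/\sigma)\rangle.$$

Let $A,A'$ be the products of the last two steps on the two cones. Then $\|A'^*\mathsf OA\|_{\rm HS}^2$ is a partition function on a torus with two conjugate insertions. It is bounded below by Lemma 5.1(2) and Gaussian comparison. It is at most $L^C$ by Corollary 2.4, and so is its analogue with one step on each side. Replacing the outer steps by rank one operators, we obtain as $\Lambda\to\infty$

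$$|\langle\psi_{k'},\mathsf O\psi_k\rangle|=(1+o(1))\,\|\psi_k\|\|\psi_{k'}\|\,\frac{\|A'^*\mathsf OA\|_{\rm HS}}{\|A\|_{\rm HS}\|A'\|_{\rm HS}}.$$

The last factor is asymptotically unchanged by a common shift $y$ of $k$ and $k'$. For the denominator this is (5.2). The square of the numerator is a constant times $e^{F(y)}$, where $F(y):=\log\chi(f+2\pi y\mathsf w)$ and $f$ is the linear functional defining the insertions. The function $F$ is periodic. By Lemma 4.1(3) and (5.2),

$$F(y+y')+F(y-y')\ge2F(y)-O(e^{-cL}).$$

Taking $y$ at a maximum shows that the oscillation of $F$ is $O(e^{-cL})$.

In both identities of Proposition 3.3, the two sides differ by such a shift modulo integers. The last factor therefore cancels. In the first identity the powers of $\Lambda$ agree, because $\kappa/\sigma=\kappa'/\sigma'$. Letting $\Lambda\to\infty$ gives

$$u_\sigma(P-\kappa)u_{\sigma'}(P+\kappa')=u_\sigma(P+\kappa)u_{\sigma'}(P-\kappa').$$

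In the second identity take $\sigma=\sigma'$ small. The exponents of $\Lambda$ differ by $4g\kappa/\sigma=1$, which matches the factor $\Lambda$ in Proposition 3.3. What remains is (5.4). □

# 6 Continuation in the cone angle

## 6.1 A Carlson-type theorem

Let $\mathscr A$ be the class of functions $h$ on $(\tau_0,\infty)$ with $|h|\le e^{C\tau}$ and the following property. For all large $L$ there are holomorphic functions $D_L,B_L$ on $\{\Re e(\tau)>\tau_0\}$, bounded by $e^{C\Re e(\tau)}$, such that on the real axis

$$|D_L-hB_L|\le e^{C\tau-cL},\qquad|B_L|\ge e^{-C\tau}L^{-C}.$$

This class is an algebra. It contains $\tau\mapsto u_{1/\tau}(k)^2$ for $|k|<\frac12$. Indeed, take for $D_L$ and $B_L$ subsequential limits of $\langle\psi_k(s;\bar\tau),\psi_k(s;\tau)\rangle$ and $\langle\psi_0(s;\bar\tau),\psi_0(s;\tau)\rangle$, and use Lemma 5.1 and (5.3).

**Lemma 6.1.** *An element of $\mathscr A$ that vanishes on an infinite arithmetic progression vanishes identically.*

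**Proof.** Multiplying $D_L$ and $B_L$ by $e^{-C\tau}$, we may assume $|D_L|\le1$ and $|D_L-hB_L|\le e^{-cL}$. Let $\tau_n$ be the zeros of $h$, with spacing $a$. Let

$$b_N(\tau):=\prod_{n\le N}\frac{\tau-\tau_n}{\tau+\tau_n-2\tau_0},\qquad N:=\lfloor c'L\rfloor.$$

The product with its $n$-th factor omitted has modulus at least $e^{-CN}$ at $\tau_n$. For small $c'$, Lagrange interpolation therefore gives a function bounded by $e^{-cL/2}$ that agrees with $D_L$ at $\tau_1,\dots,\tau_N$. The maximum principle yields

$$|D_L(\tau)|\le2|b_N(\tau)|+e^{-cL/2}\lesssim_\tau L^{-2(\tau-\tau_0)/a}.$$

Since $|B_L(\tau)|\gtrsim_\tau L^{-C}$, it follows that $h(\tau)=0$ for all large $\tau$.

Thus $|D_L|\le e^{-cL}$ on a half-line. By the two-constants theorem, $|D_L(\tau)|\le e^{-c(\tau)L}$ at every $\tau>\tau_0$. Hence $h(\tau)=0$. □

**Lemma 6.2.** *For $|k|<\frac12$, the functions $\tau\mapsto\Phi_{1/\tau}(k)^{\pm1}$ belong to $\mathscr A$. For $|P|+\kappa<\frac12$,*

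$$\frac{\Phi_\sigma(P+\kappa)}{\Phi_\sigma(P-\kappa)}=\mathsf r(P):=\Big(\frac{\pi}{g^2\gamma(g)}\Big)^{2P}\frac{\Gamma(1-2P)\Gamma(1+2gP)}{\Gamma(1+2P)\Gamma(1-2gP)},$$

*and $\mathsf r$ satisfies (5.4).*

**Proof.** Let $\sigma=1/\tau$ with $\Re e(\tau)>\tau_0$. If $|\sigma|t>1$, then $|\sinh\sigma t|\ge t\,\Re e(\sigma)\ge\tau_0/t$. Hence $|1/\sinh(\sigma t)-1/(\sigma t)|\lesssim1+t$ for all $t>0$. The other factors in (1.1) decay exponentially. So $\log\Phi_{1/\tau}(k)$ is a real multiple of $\tau$ plus a bounded holomorphic function.

Since $2g\kappa=\sigma/2$, the logarithm of the ratio is

$$2P\log\frac\pi{\gamma(g)}+\int_0^\infty\big[\sinh(4gPt)(\coth gt-\coth t)-4\nu Pe^{-2t}\big]\frac{\mathrm dt}t.$$

Evaluate it with Frullani's integral and

$$\log\frac{\Gamma(1-x)}{\Gamma(1+x)}=\int_0^\infty\Big[\frac{2\sinh(xt)}{e^t-1}-2xe^{-t}\Big]\frac{\mathrm dt}t.$$

This gives $\mathsf r$. Equation (5.4) follows from $\Gamma(1+x)=x\Gamma(x)$. □

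## 6.2 Proofs of the main theorems

**Proof. (of Theorem 1.2)** Put $h(\tau,k):=(u_{1/\tau}(k)/\Phi_{1/\tau}(k))^2$ and $\rho:=(r/\mathsf r)^2$. Then $h(\cdot,k)\in\mathscr A$ for every choice of $\tau_0$. The function $h$ is positive and even in $k$, with $h(\tau,0)=1$. With $\kappa=1/(4g\tau)$,

$$h(\tau,P+\kappa)=\rho(P)\,h(\tau,P-\kappa),\qquad|P|+\kappa<\tfrac12.\tag{6.1}$$

Both $r$ and $\mathsf r$ satisfy (5.4), and $\rho(-P)=1/\rho(P)$. Hence $\rho(P)=\rho(P-\frac12)$ for $0<P<\frac12$.

For $|k|<\frac14$, consider the quotient $h(\tau,k+\frac14)/h(\tau,k-\frac14)$. By (6.1) and the periodicity of $\rho$, it is $2\kappa$-periodic in $k$. By evenness it equals one at $k=0$. For fixed $k\ne0$, the function

$$h(\tau,k+\tfrac14)-h(\tau,k-\tfrac14)$$

therefore vanishes at $\tau=n/(2g|k|)$, $n\in\mathbb N$. By Lemma 6.1 it vanishes for all $\tau$.

Taking $\kappa=\frac14$ in (6.1), we conclude that $\rho=1$ on $(-\frac14,\frac14)$. By periodicity, and since $\rho(\frac14)^2=1$, we have $\rho\equiv1$.

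Now (6.1) gives $h(\tau,k)=1$ at $\tau=n/(2g|k|)$, for every $0<|k|<\frac12$. Lemma 6.1 gives $h\equiv1$, and Proposition 5.2 completes the proof. □

**Proof. (of Theorem 1.1)** The limit $\varepsilon\to0$ exists by Corollary 2.3, and it is unchanged by opening a hole at the origin and shrinking it. Call it $G_R(q)$. For real $|q|<\frac12$, the claim is Theorem 1.2 with $\sigma=2\nu$, after the scaling that sets $\mu=1$.

The functions $G_R$ are holomorphic on the strip $|\Re e(q)|<1/2g$. We show that they are locally bounded, uniformly in $R$. By Corollary 2.4(2) and Gaussian domination, it suffices to bound all exponential moments of the average of $\theta$ over the unit circle.

Write this average as a sum of increments over dyadic annuli out to the Dirichlet boundary. By Lemma 4.1(2), the moment of order $y$ is at most the product of the moments for the separate annuli. Apply Lemma 4.3 on the cylinder, with $t_0$ depending on $y$. An annulus of large circumference $L$ contributes at most $e^{C_y/L}$, so the product converges.

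The claimed formula is holomorphic on the same strip. Vitali's theorem extends the convergence from $(-\frac12,\frac12)$ to all of it. □
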